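\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\CS}{\widehat{\mathbb{C}}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\LL}{\Lambda}
\newcommand{\xo}{X^{\omega}}
\newcommand{\img}[1]{\mathop{\mathrm{IMG}}(#1)}
\newcommand{\diam}{\operatorname{diam}}

\title{Iterated Monodromy Groups as Abstract Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Nekrashevych, the Julia set of an expanding map is
determined by the action of its iterated monodromy group on a rooted
tree. We show that for post-critically finite rational functions the
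abstract group is enough, up to finite branched coverings. If $\img f$
and $\img g$ are isomorphic and $f$ is not a power, Chebyshev or
Latt\`es map, then there are continuous maps between the two Julia sets
whose compositions are iterates of $f$ and of $g$. For polynomials,
some iterates are conjugate on the Julia sets. In general the coverings
can not be avoided: we construct two hyperbolic functions with
isomorphic groups and non-homeomorphic Julia sets.
\end{abstract}

\section{Introduction}

This paper asks how much of the dynamics of a rational function is
remembered by its iterated monodromy group, when the group is known
only up to isomorphism.

Let $f$ be a rational function of degree at least $2$ with finite
post-critical set $P$. The group $\pi_1(\CS\setminus P,t)$ acts by
monodromy on the tree of iterated preimages of $t$. Its image in the
automorphism group of the tree is the \emph{iterated monodromy group}
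$\img f$.

The main theorem of V.~Nekrashevych's paper \cite[Theorem~4.6]{nek03}
recovers an expanding map on its Julia set from this group. It was
extended to all post-critically finite rational functions in
\cite[Theorem~6.4.4]{nek05}. The construction needs the group, the
action on the tree, and the self-similarity of this action. We remove
the last two from the data.

Several results in this direction are known. Nekrashevych
\cite{nek18} embedded the iterated monodromy group of an expanding
self-covering into a larger group, of Higman--Thompson type, whose
isomorphism class is a complete invariant of the map. For $\img f$
itself, the isomorphism problem was solved in some families related to
quadratic polynomials \cite{nek07}. The tool there is that a
\emph{weakly branch} group determines its action on the boundary of
the tree \cite{rubin,ln}. This property, or a stronger one, has been
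checked for particular classes, such as quadratic polynomials \cite{bn}
and quadratic functions without periodic critical points \cite{peng},
with the usual exceptions. For branch contracting groups, N.~Matte Bon,
V.~Nekrashevych and T.~Zheng \cite{mnz} relate local cut points of the
limit $G$-space to a property of the abstract group. We know of no
earlier result that recovers the dynamics from the abstract group for
all post-critically finite polynomials, or for rational functions.

Our main result is Theorem~\ref{th:main}. Call a function
\emph{exceptional} if it is conjugate to $z^{\pm d}$, to a Chebyshev
polynomial up to sign, or to a Latt\`es map. Let $f$ and $g$ be
post-critically finite, let $f$ be non-exceptional, and suppose that
$\img f\cong\img g$. We prove that there are $a,b\ge1$ and continuous
surjections $p\colon J(f)\to J(g)$ and $q\colon J(g)\to J(f)$ between
the Julia sets such that
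\[
q\circ p=f^a,\qquad p\circ q=g^b .
\]
Thus each Julia set is a finite branched covering of the other, and the
natural extensions of $f^a|_{J(f)}$ and $g^b|_{J(g)}$ are conjugate. If
one of the two functions is a polynomial, then some iterates are
conjugate on the Julia sets themselves. This gives a complete solution
of the isomorphism problem for hyperbolic post-critically finite
polynomials (Corollary~\ref{cor:poly}).

One would like to say simply that $\img f$ determines $J(f)$ up to
homeomorphism. This is false, even for the hyperbolic functions
considered in \cite{nek03}. Theorem~\ref{th:example} gives two
hyperbolic functions of degree $48$ with isomorphic groups, such that
one Julia set is disconnected by a pair of points and the other is not.
Passing to iterates is also necessary, since $\img{f^n}=\img f$.

The proof has two parts. In Section~\ref{s:boundary} we show that
$\img f$ is weakly branch for every non-exceptional $f$
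(Theorem~\ref{th:wb}), and that the group determines the levels of the
tree up to a bounded error. The inputs are G.~Levin's theorem on
symmetries of Julia sets and the genus bound for the curves
$f^n(z)=f^n(w)$. The statement about levels is an analog of the
theorems on decompositions of iterates due to M.~Zieve and
P.~M\"uller for polynomials \cite{zm} and to F.~Pakovich for tame
functions \cite{pak}.

An isomorphism therefore gives maps of bounded degree between the
finite Schreier graphs of $f$ and of $g$. These maps need not respect
the plane embeddings of the graphs. In Section~\ref{s:julia} we prove
that they are nevertheless equicontinuous. The argument is a
length--area estimate in which each face of a graph is treated as a
point with a weight. This idea is O.~Schramm's transboundary extremal
length \cite{schramm}, and the device of setting aside boundedly many
large faces is borrowed from M.~Bonk \cite{bonk}.

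We treat only post-critically finite rational functions. Some
restriction is needed, since all expanding endomorphisms of a torus
have the same group, whatever their degrees. We do not know what the
right statement is for general expanding maps.

\section{Preliminary definitions}

\subsection{Standard actions}\label{ss:standard}

The facts in this subsection are classical, see \cite{dh},
\cite[\S19]{milnor} and \cite[Chapter~6]{nek05}.

Let $f$ be a post-critically finite rational function of degree
$d\ge2$. Let $\nu(z)$ be the least common multiple of the local degrees
$\deg_wf^n$ over all $n\ge0$ and $w\in f^{-n}(z)$. Then $\nu>1$ exactly
on $P$, and $\nu=\infty$ exactly on the cycles containing critical
points. There are no such cycles if and only if $J(f)=\CS$. The number
$\nu(z)\deg_zf$ divides $\nu(f(z))$, and the two are equal for all $z$
if and only if $f$ is exceptional. In the exceptional case $\img f$ is
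$\Z$, the infinite dihedral group, or virtually $\Z^2$, and $J(f)$ is
respectively a circle, a segment, or the sphere.

\emph{Until Section~\ref{s:examples}, except in
Theorem~\ref{th:main}, all functions are assumed to be post-critically
finite and non-exceptional.} The orbifold $\OO=\{\nu<\infty\}$ with
weights $\nu$ is then hyperbolic and has finite area. Let
$\pi\colon\HH\to\OO$ be its universal covering, $\Pi$ the deck group,
and $\rho$ the hyperbolic metric. Fix $o\in\HH$ with
$t=\pi(o)\notin P$, and let $B_R$ be the closed ball of radius $R$
about $o$.

Let $X$ be an alphabet of $d$ letters, one of which is called $0$. The
inverse branches of $f$ at $t$ lift to holomorphic maps
$\sigma_x\colon\HH\to\HH$, $x\in X$, with $f\pi\sigma_x=\pi$. For a
word $v=x_1\ldots x_n$ put
\[
\sigma_v=\sigma_{x_n}\cdots\sigma_{x_1},\qquad z_v=\sigma_v(o),\qquad
\LL(v)=\pi(z_v).
\]
Then $\LL\colon X^n\to f^{-n}(t)$ is a bijection and
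$f(\LL(vx))=\LL(v)$. The \emph{standard action} of $\gamma\in\Pi$ on
words and the \emph{restrictions} $\gamma|_v\in\Pi$ are defined by
\begin{equation}\label{eq:rec}
\sigma_v\gamma=\gamma|_v\,\sigma_{v^\gamma}.
\end{equation}
We have $(vw)^\gamma=v^\gamma w^{\gamma|_v}$, and $G=\img f$ is the
quotient of $\Pi$ by the kernel of this action.

The action is \emph{self-replicating}: for all $v,w\in X^n$ and
$\delta\in\Pi$ there is $\gamma$ with $\sigma_v\gamma=\delta\sigma_w$.
Indeed, a path from $\LL(v)$ to $\LL(w)$ can be moved off $f^{-n}(P)$,
and it is then a lift of a loop.

The group $G$ acts on the boundary $\xo$ of the tree, and the uniform
measure is its only invariant probability measure. We write $\xi_n$ for
the prefix of length $n$ of $\xi\in\xo$, and $\PP_n$ for the partition
of $\xo$ into the cylinders $v\xo$, $v\in X^n$. A bar over a group
denotes its closure in the automorphism group of the tree.

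Let $s_z\in G$ be given by a small loop around $z$. It has order
$\nu(z)$. The cycles of $s_z$ on $X^n$ correspond to the points
$w\in f^{-n}(z)$. The cycle of $w$ has length $k=\deg_wf^n$, and the
restrictions of $s_z^k$ at its words are conjugate to $s_w$.

By the Schwarz lemma, $\|\sigma_x'\|<1$ everywhere in the hyperbolic
metric. The function $\max_x\|\sigma_x'\|$ descends to $\OO$, and every
compact subset of $\OO$ lies in a compact set $K$ with
$f^{-1}(K)\subset K$. Hence for each $R$ there is $\lambda<1$ such that
\[
r_v(R):=\sup_{B_R}\|\sigma_v'\|\le\lambda^{|v|}\qquad\text{for all }v.
\]
It follows that $\rho(z_{xv},z_v)$ is exponentially small in $|v|$. So
all the points $z_v$ lie in one ball $B_{R_0}$. The sets $\LL(X^n)$
converge to $J(f)$ in the Hausdorff metric.

\subsection{Metrics on the levels}

\begin{lemma}\label{l:area}
For every $R$ there are $C$ and $\kappa\le1$ such that
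$\sum_{v\in X^k}r_v(R)^2\le C\kappa^k$ for all $k$. If $J(f)\ne\CS$,
one can take $\kappa<1$.
\end{lemma}

\begin{proof}
The function $\Sigma_k=\sum_{v\in X^k}\|\sigma_v'\|^2$ descends to
$\OO$, and its integral over a set $K$ is the area of $f^{-k}(K)$. For
holomorphic $\sigma\colon\HH\to\HH$, the value $\|\sigma'(z)\|^2$ is at
most an absolute constant times the integral of $\|\sigma'\|^2$ over
the unit ball about $z$. (Move $z$ and $\sigma(z)$ to the center of the
unit disc and use the mean value inequality.) Hence the sum in the
lemma is at most a constant times $\int_{B_{R+1}}\Sigma_k$, which is
bounded because $\OO$ has finite area.

Let $J(f)\neq\CS$. Take a compact $K\supset\pi(B_{R+1})$ with
$f^{-1}(K)\subset K$, and put $M_k=\sup_K\Sigma_k$. The chain rule
gives $M_{k+j}\le M_kM_j$. By the mean value inequality, $M_k$ is at
most a constant times the area of $f^{-k}(K')$ for a compact
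$K'\subset\OO$. These sets eventually lie in any neighborhood of
$J(f)$, which has area zero (see \cite[Theorem~3.9]{mcm}). So
$M_k\to0$, and therefore $M_k$ decays exponentially.
\end{proof}

For $0\le k\le n$ and $v,w\in X^n$, let $\rho_k(v,w)$ be the distance
between $\LL(v)$ and $\LL(w)$ in the path metric $(f^k)^*\rho$. If
$v=v_1u$ and $w=w_1u_1$ with $|u|=|u_1|=k$, then
\begin{equation}\label{eq:rhok}
\rho_k(v,w)=\min\{\rho(z_{v_1},\gamma z_{w_1}):\gamma\in\Pi,\
u^\gamma=u_1\}.
\end{equation}
We call $u$ the \emph{$k$-suffix} of $v$, and write $\diam_k$ for the
diameter in $\rho_k$. The metric $\rho_0$ is the distance in $\OO$.

\begin{lemma}\label{l:metrics}
The following hold, with constants independent of $n$.
\begin{enumerate}
\item[(a)] If $j\le k$, then $\rho_j\le\rho_k$. If $\rho_k(v,w)\le R$
and the $k$-suffix of $v$ is $u_1u$ with $|u|=j$, then
$\rho_j(v,w)\le R\,r_{u_1}(R+R_0)$. This bound tends to zero as
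$k-j\to\infty$.
\item[(b)] Words with the same $k$-suffix are within $\rho_k$-distance
$2R_0$. The number of $k$-suffixes occurring in a $\rho_k$-ball of
radius $R$ is bounded in terms of $R$.
\item[(c)] For $h\in G$, the distances $\rho_k(v,v^h)$ are bounded in
terms of $h$, and $\rho_0(v,v^h)\to0$ uniformly as $n\to\infty$.
\item[(d)] For each $k$ there is $\delta>0$ such that
$\rho_0(v,w)<\delta$ implies $\rho_k(v,w)\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), apply $\sigma_{u_1}$ to the geodesic in \eqref{eq:rhok} and
use \eqref{eq:rec}. Part (b) holds because $z_v\in B_{R_0}$ and $\Pi$
is discrete. For (c), use \eqref{eq:rhok} with $k=n$, and then (a).
Part (d) is uniform continuity on the compact set
$f^{-k}(\pi B_{R_0})$.
\end{proof}

The \emph{Schreier graph} of a finite generating set $S$ on $X^n$ has
an edge from $v$ to $v^s$ for every $v\in X^n$ and $s\in S$.

\begin{lemma}\label{l:paths}
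\begin{enumerate}
\item[(a)] Fix a finite generating set of $G$. For every $R$ there is
$R'$ such that any $v,w\in X^n$ with $\rho_k(v,w)\le R$ are joined in
the Schreier graph by a path of $\rho_k$-diameter at most $R'$.
\item[(b)] Let $S$ be a finite generating set of $\Pi$, let $s\in S$
and $\varepsilon>0$. There is $N$ such that for all large $n$ there is
a word in $S^{\pm1}$ with the following properties. It fixes $0^n$, its
restriction at $0^n$ is $s$, and the closed path it defines at $0^n$ is
a union of at most $N$ consecutive subpaths of $\rho_0$-diameter at
most $\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{l:metrics}(c), in (a) we may use a generating set $S$ of
$\Pi$. Let $\Delta_n$ be the graph whose vertices are the maps
$\tau=\gamma\sigma_v$, where $\gamma\in\Pi$ and $v\in X^n$, with $\tau$
joined to $\tau s$ for $s\in S^{\pm1}$. We place the vertex $\tau$ at
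the point $\tau(o)\in\HH$. By \eqref{eq:rec}, the map
$\gamma\sigma_v\mapsto v$ takes paths to paths of the Schreier graph.

For $s\in S^{\pm1}$ choose a word $\hat s$ with
$\sigma_0\hat s=s\sigma_0$, and let $L$ bound the lengths of these
words. \emph{Refine} an edge from $\tau$ to $\tau s$ in $\Delta_k$ to
the path from $\tau\sigma_0$ to $\tau s\sigma_0$ in $\Delta_{k+1}$
spelled by $\hat s$. Its vertices are placed in $\tau(B)$ for a fixed
ball $B$, so within $O(\lambda^k)$ of $\tau(o)$ for some $\lambda<1$.
Repeated refinement gives a path in $\Delta_n$ from
$\tau\sigma_0^{n-k}$ to $\tau s\sigma_0^{n-k}$, still within
$O(\lambda^k)$ of $\tau(o)$. To get (b), refine the edge from $1$ to
$s$ of $\Delta_0$ first $k$ times, with $k$ large, and then $n-k$ more
times. One can take $N=L^k$.

Let $v=x_1\ldots x_n$ and $\tau_i=\sigma_{x_{i+1}\ldots x_n}$. By
self-replication, $\tau_i\sigma_{x_i}$ and $\tau_i\sigma_0$ are joined
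in $\Delta_{n-i+1}$ by a path of bounded length. Refining these paths
to $\Delta_n$ and concatenating, we join $\sigma_v$ to $\sigma_0^n$
inside a fixed ball. Also $\sigma_0^n$ is joined to $\gamma\sigma_0^n$
inside a ball depending only on $\gamma$.

Now let $v,w,\gamma$ be as in \eqref{eq:rhok}, with $\rho_k(v,w)\le R$.
There are finitely many possible $\gamma$. Hence $\sigma_{v_1}$ and
$\gamma\sigma_{w_1}$ are joined in $\Delta_{n-k}$ inside a ball
depending only on $R$. Replacing each vertex $\delta\sigma_y$ of this
path by the word $yu^\delta$ gives the path required in (a).
\end{proof}

By Lemmas~\ref{l:metrics}(b) and~\ref{l:paths}(a), for every
$u\in X^k$ we can choose a connected set of vertices $\T_u\subset X^n$
that contains all words ending in $u$ and has uniformly bounded
$\rho_k$-diameter. We call it a \emph{tile}.

\subsection{Two rigidity theorems}

The first theorem is due to Levin \cite{levin}. The form below is a
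special case of \cite[Theorem~2.1 and Corollary~2.4]{dfg}.

\begin{theorem}\label{th:levin}
Let $f$ be non-exceptional, $\mu$ its measure of maximal entropy, and
$U$ a disc meeting $J(f)$. There are only finitely many holomorphic
maps $\varphi\colon U\to\CS$ with $\varphi^*\mu=\mu|_U$.
\end{theorem}

A level-transitive group of tree automorphisms is \emph{weakly branch}
if every cylinder contains the support of a non-trivial element. The
second theorem is due to Y.~Lavreniuk and V.~Nekrashevych \cite{ln},
and also follows from the work of M.~Rubin \cite{rubin}. See
\cite[Section~2.10]{nek05}.

\begin{theorem}\label{th:rubin}
Every isomorphism between weakly branch groups is induced by a
homeomorphism between the boundaries of the trees.
\end{theorem}

\section{Reconstruction of the action}\label{s:boundary}

\subsection{Orbits of pairs}

We use the following remark twice. \emph{An orbit of positive measure
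of a closed group of automorphisms of a regular rooted tree is open in
the boundary.} Indeed, in the subtree spanned by the orbit, all
vertices of one level have the same number of children. If the measure
is positive, this number is eventually the full one.

\begin{proposition}\label{pr:pairs}
Let $\xi\ne\zeta$ be points of $\xo$.
\begin{enumerate}
\item[(a)] Some element of $G$ is trivial on a neighborhood of $\xi$
and moves $\zeta$.
\item[(b)] The $\overline G$-orbit of $(\xi,\zeta)$ is open in
$\xo\times\xo$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Z_n$ be the normalization of the irreducible component of the
curve $f^n(z)=f^n(w)$ in $\CS\times\CS$ that contains
$(\LL(\xi_n),\LL(\zeta_n))$. Let $\alpha_n,\beta_n\colon Z_n\to\CS$ be
the projections. Over $\CS\setminus P$, the map
$f^n\alpha_n=f^n\beta_n$ is the covering defined by the $G$-orbit of
$(\xi_n,\zeta_n)$. So $\alpha_n$ and $\beta_n$ have the same degree
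$D_n$, and this orbit has $d^nD_n$ elements.

We claim that some $\alpha_n$ has a critical value outside $P$. Suppose
not, and take a disc $U\subset\CS\setminus P$ meeting $J(f)$. Then for
each $n$ there is a holomorphic branch $\varphi_n$ of
$\beta_n\alpha_n^{-1}$ on $U$. Since $f^n\varphi_n=f^n$ and
$f^*\mu=d\cdot\mu$, we have $\varphi_n^*\mu=\mu$. By
Theorem~\ref{th:levin}, $\varphi_n=\varphi_m$ for some $n$ and
infinitely many $m$. For these $m$ we have $f^n\alpha_m=f^n\beta_m$ on
$Z_m$, so $\xi_{m-n}=\zeta_{m-n}$. This contradicts $\xi\neq\zeta$.

Let $y$ be a critical point of $\alpha_n$ with $\alpha_n(y)\notin P$.
Take a loop at $\LL(\xi_n)$ in $\CS\setminus f^{-n}(P)$ which goes to
$\alpha_n(y)$, encircles it and returns the same way, and whose lift to
$Z_n$ from the base point runs to $y$. This lift is not closed, while
the loop is contractible in $\CS\setminus P$. Hence the image of the
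loop under $f^n$ fixes $\xi_n$, has trivial restriction there, and
moves $\zeta_n$. This proves (a).

For $m>n$, the map $f^{m-n}\times f^{m-n}$ induces
$\psi\colon Z_m\to Z_n$ of degree $d^{m-n}D_m/D_n$, and
$f^{m-n}\alpha_m=\alpha_n\psi$. Since $f^{m-n}$ is unramified over
$\alpha_n(y)$, at each point of $\psi^{-1}(y)$ the local degree of
$\alpha_m$ is at least twice that of $\psi$. So $\alpha_m$ has at least
$d^{m-n}D_m/D_n$ critical points, counted with multiplicity.

On the other hand, a curve of bidegree $(D_m,D_m)$ has genus at most
$(D_m-1)^2$. By the Riemann--Hurwitz formula, $\alpha_m$ has at most
$2D_m(D_m-1)$ critical points. Hence $D_m\ge d^{m-n}/(2D_n)$. The orbit
of $(\xi_m,\zeta_m)$ thus fills a proportion of $X^m\times X^m$ that is
bounded below. The $\overline G$-orbit of $(\xi,\zeta)$ has positive
measure, so it is open.
\end{proof}

We write $\PP\preceq\QQ$ if the partition $\QQ$ refines $\PP$.

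\begin{corollary}\label{cor:blocks}
There is $c$ with the following property. If $\QQ$ is a $G$-invariant
partition of $\xo$ into clopen sets, and $n$ is the largest number with
$\PP_n\preceq\QQ$, then $\QQ\preceq\PP_{n+c}$.
\end{corollary}

\begin{proof}
The pairs with different first letters form a compact set, which is
partitioned into open $\overline G$-orbits. So there is $c$ such that
each of these orbits is a union of products of cylinders of level $c$.

Some class of $\QQ$ contains points $\xi,\zeta$ whose longest common
prefix has length $n$. By self-replication, the orbit of $\zeta$ under
the stabilizer $\overline G_\xi$ contains $\zeta_{n+c}\xo$. This orbit
lies in the same class. By transitivity, every cylinder of level $n+c$
lies in a class.
\end{proof}

\subsection{Elements with small support}

\begin{lemma}\label{l:open}
If a subgroup $A\le G$ is normalized by a subgroup $H\le G$ of finite
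index and moves $\xi$, then the $\overline A$-orbit of $\xi$ is open.
\end{lemma}

\begin{proof}
The orbit is invariant under $\overline H_\xi$ and contains a point
$\zeta\ne\xi$. The $\overline G_\xi$-orbit of $\zeta$ is open, and
$\overline H_\xi$ has finite index in $\overline G_\xi$. So the
$\overline A$-orbit of $\xi$ has positive measure.
\end{proof}

\begin{lemma}\label{l:fixed}
There is $h\in G$, $h\ne1$, whose set of fixed points in $\xo$ has
non-empty interior, and either is not open or has measure greater than
$1/2$.
\end{lemma}

\begin{proof}
Since $f$ is not exceptional, there is $z$ such that $\nu(z)<\infty$
and $\nu(z)\deg_zf\neq\nu(f(z))$. Choose $n\ge1$ such that $y=f^n(z)$
is periodic, and let $l$ be its period. The number
$k=\nu(z)\deg_zf^n$ is a proper divisor of $\nu(y)$. So $s_y^k\ne1$,
and $s_y^k$ is trivial on the cylinders of the cycle corresponding to
$z$.

Suppose $\nu(y)<\infty$. Then $\deg_yf^l=1$. The points
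$y\in f^{-jl}(y)$ define a ray fixed by $s_y$, and the restrictions of
$s_y^k$ along it at the levels $jl$ are conjugate to $s_y^k$. This ray
is a fixed point of $h=s_y^k$ that is not interior to the fixed set.

Suppose $\nu(y)=\infty$. The cycle of $y$ does not contain $z$, so it
is not totally invariant, and $\deg_yf^l<d^l$. Hence the sum of
$\deg_wf^j$ over $w\in P\cap f^{-j}(y)$ is $o(d^j)$. For large $j$,
more than half of the words of $X^j$ lie in cycles of $s_y$ that
correspond to points outside $P$. A suitable positive power $h$ of
$s_y$ is trivial on all their cylinders. We have $h\neq1$, because
$s_y$ has infinite order.
\end{proof}

\begin{lemma}\label{l:prime}
Let $H$ be a normal subgroup of finite index in $G$, and let $A,B$ be
normal subgroups of $H$. If both move $\xi$, then $[A,B]$ moves $\xi$.
\end{lemma}

\begin{proof}
Suppose not. Being normal in $H$, the group $[A,B]$ is then trivial on
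the $\overline H$-orbit of $\xi$. Let $K_n\le G$ be the pointwise
stabilizer of $\xi_n\xo$. The subgroups $K_nH$ increase, so they
stabilize. By Lemma~\ref{l:open}, we can choose $v=\xi_n$ so that
$K_nH=K_mH$ for all $m\ge n$, and so that $v\xo$ lies in the orbits of
$\xi$ under both $\overline A$ and $\overline B$.

Let $A_v,B_v,H_v$ be the groups of restrictions at $v$ of those
elements of $\overline A,\overline B,H$ that fix $v$. The compact
groups $A_v$ and $B_v$ commute and are transitive on $\xo$. So $B_v$ is
simply transitive. It is normalized by $H_v$, and $H_v$ is normal in
$G$ by self-replication.

Let $h$ be as in Lemma~\ref{l:fixed}, and write $\xi=v\xi'$. After a
conjugation, $h$ is trivial near $\xi'$. Choose $\tilde h\in G$ fixing
$v$ with $\tilde h|_v=h$. Then $\tilde h\in K_m\subset K_nH$ for some
$m\ge n$, and it follows that $h\in H_v$.

Identify $B_v$ with $\xo$ by the orbit map of $\xi'$. The fixed set of
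$h$ becomes the centralizer of $h$ in $B_v$. This is a proper subgroup
with non-empty interior. So it is open and has measure at most $1/2$,
contrary to the choice of $h$.
\end{proof}

\begin{theorem}\label{th:wb}
The iterated monodromy group of every non-exceptional post-critically
finite rational function is weakly branch. It is not virtually abelian.
\end{theorem}

\begin{proof}
Let $V$ be a cylinder of positive level and $\xi\in V$. By
Proposition~\ref{pr:pairs}(a) and compactness, the complement of $V$ is
covered by cylinders $U_1,\ldots,U_r$ whose pointwise stabilizers all
move $\xi$. Let $H$ be a level stabilizer preserving every $U_i$, and
let $A_i$ be the pointwise stabilizer of $U_i$ in $H$.

By Lemma~\ref{l:open}, the orbit of $\xi$ under the pointwise
stabilizer of $U_i$ in $G$ is infinite. So its finite-index subgroup
$A_i$ moves $\xi$. The $A_i$ are normal in $H$. By Lemma~\ref{l:prime}
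and induction, $A_1\cap\cdots\cap A_r$ moves $\xi$. This group is
supported in $V$.

The last assertion is Lemma~\ref{l:prime} with $A=B=H$.
\end{proof}

\section{Reconstruction of the Julia set}\label{s:julia}

In this section one group $G$ acts on words over $X$ as $\img f$ and on
words over $Y$ as $\img g$. We put $e=\deg g=|Y|$ and mark the objects
attached to $g$ by a prime.

Choose a bouquet of $|P|-1$ simple loops at $t$, such that each
complementary component contains one point of $P$. The loops give a
generating set $S$ of $\Pi$, and hence of $G$. We use $S$ for the
Schreier graphs on both $X^n$ and $Y^m$.

The preimage of the bouquet under $f^n$ is the Schreier graph on $X^n$,
drawn on the sphere as a connected graph. For a face $F$, let
$\partial F\subset X^n$ be the set of its vertices. It is connected,
and every vertex belongs to at most $2|S|$ faces. If $J(f)=\CS$, then
the local degrees of the iterates are bounded, so the faces have
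bounded length.

A \emph{$D$-map} is a $G$-equivariant map $\theta\colon X^n\to Y^m$
whose fibers have at most $D$ points. It is a covering of the Schreier
graphs, and $e^m\le d^n\le De^m$. Until Proposition~\ref{pr:sphere} we
assume that
\begin{equation}\label{eq:H}
J(f)=\CS\quad\text{or}\quad J(g)\ne\CS .
\end{equation}
This holds automatically when $g=f$. Constants may depend on $D$ and on
the two actions, but not on $n$, $m$ or $\theta$.

\subsection{Faces of the Schreier graphs}

\begin{lemma}\label{l:faces}
There is $C$ such that for every $D$-map $\theta\colon X^n\to Y^m$,
every $j\le m$ and every $u\in Y^j$,
\[
\sum_F\min\{1,\diam_j'\theta(\partial F)\}^2\le C ,
\]
where $F$ ranges over the faces for which some word of
$\theta(\partial F)$ ends in $u$. If $J(f)=\CS$ and $J(g)\neq\CS$, then
the sum is at most $C\kappa^{m-j}$ with $\kappa<1$.
\end{lemma}

\begin{proof}
Let $c_1$ bound the $\rho'_k$-lengths of the edges, and $c_2$ the
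$\rho'_k$-diameters of the tiles $\T_y\subset Y^m$, $y\in Y^k$, for all
$k\le m$. Put $c_3=c_1+2c_2+1$ and fix $R\ge6c_3$.

\emph{Claim. For $k\le m$ and $y\in Y^k$, there are boundedly many
faces $F$ such that $\theta(\partial F)$ contains a word ending in $y$
and $\diam'_k\theta(\partial F)>R$.}

Start at such a word $w_0$ and walk along $\theta(\partial F)$. We meet
words $w_1$ and $w_2$ whose $\rho'_k$-distances from $w_0$ lie in
$[c_3,c_3+c_1]$ and $[2c_3,2c_3+c_1]$ respectively. The three words are
more than $2c_2$ apart, so the tiles of their $k$-suffixes are
disjoint. By Lemma~\ref{l:metrics}(b), there are boundedly many
possibilities for these suffixes. The preimage of a tile under $\theta$
has at most $D$ connected components.

Thus $\partial F$ meets three disjoint connected subgraphs, which form
a triple from a list of bounded size. If three faces met the same
triple, we could put a new vertex in each of them and obtain a plane
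graph with a $K_{3,3}$ minor. So each triple serves at most two faces,
and the claim follows.

For each face in the sum, choose $w_F\in\theta(\partial F)$ ending in
$u$. By the claim, the faces with $\diam'_j\theta(\partial F)>R$
contribute a bounded amount. For any other face, let $k\in[j,m]$ be the
largest number with $\diam'_k\theta(\partial F)\le R$, and let $u_1u$
be the $k$-suffix of $w_F$. By Lemma~\ref{l:metrics}(a),
\[
\diam_j'\theta(\partial F)\le2R\,r'_{u_1}(R+R'_0).
\]
Boundedly many faces have given $k$ and $u_1$. For $k<m$ this is the
claim at level $k+1$. For $k=m$ the word $w_F$ is determined, and there
are at most $2|S|D$ such faces. By Lemma~\ref{l:area} for $g$, the
faces with a given $k$ contribute $O(\kappa^{k-j})$.

If $J(g)\ne\CS$, then $\kappa<1$ and we sum over $k$. If $J(f)=\CS$,
then the faces have bounded length, and we take $R$ so large that $k=m$
for all of them. This also gives the last assertion.
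\end{proof}

Put $\ell(F)=\diam'_0\theta(\partial F)$. The metrics $\rho_0'$ are
uniformly bounded, so the case $j=0$ gives a constant $E$ with
\begin{equation}\label{eq:energy}
\sum_F\ell(F)^2\le E .
\end{equation}

\subsection{Equicontinuity}

\begin{proposition}\label{pr:equi}
For every $\eta>0$ there are $\delta>0$ and $n_0$ such that for every
$D$-map $\theta\colon X^n\to Y^m$ with $n\ge n_0$,
\[
\rho_0(v,w)<\delta\quad\Longrightarrow\quad
\rho'_0(\theta(v),\theta(w))<\eta .
\]
\end{proposition}

\begin{proof}
We will choose integers $L$ and $j_1$, in this order, and then $\delta$
and $n_0$. The constants $C_1,C_2,N$ below do not depend on these
choices. Fix $v\in X^n$ and put $\varphi_j=\rho_j(v,\cdot)$.

\emph{Step 1. A cut of small weight.} Call a face \emph{$j$-active} if
it has a vertex with $\varphi_j\le2$ and a vertex with $\varphi_j>1$.
Call it \emph{$j$-short} if $\diam_j\partial F\le1/2$.
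Lemma~\ref{l:faces} for the identity map of $X^n$, together with
Lemma~\ref{l:metrics}(b), gives
\[
\sum_{F\ j\text{-active}}\min\{1,\diam_j\partial F\}^2\le C_1 .
\]
In particular, at most $4C_1$ of the $j$-active faces are not
$j$-short.

On a $j$-short $j$-active face we have $1/2<\varphi_j\le5/2$. By
Lemma~\ref{l:metrics}(a), there is $l$ such that
$\varphi_{j+l}\le5/2$ implies $\varphi_j\le1/2$. So for the $L$ values
$j=j_1,j_1+l,\ldots,j_1+(L-1)l$, the families of $j$-short $j$-active
faces are pairwise disjoint. By \eqref{eq:energy}, one of these
families has $\sum\ell(F)^2\le E/L$. Fix the corresponding $j$.

For $\tau\in[1,2]$, let $\mathcal F_\tau$ be the set of $j$-short faces
having a vertex with $\varphi_j\le\tau$ and a vertex with
$\varphi_j>\tau$. By the Cauchy--Schwarz inequality,
\[
\int_1^2\sum_{F\in\mathcal F_\tau}\ell(F)\,d\tau
\le\sum_{\substack{F\ j\text{-short}\\ \text{and }j\text{-active}}}
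\ell(F)\diam_j\partial F\le\sqrt{C_1E/L}=:\varepsilon .
\]
Fix $\tau$ with $\sum_{F\in\mathcal F_\tau}\ell(F)\le\varepsilon$. Let
$U$ be the connected component of $v$ in $\{\varphi_j\le\tau\}$. If
$\delta$ is small and $n$ is large, depending on $j_1$ and $L$, then
$\rho_0(v,w)<\delta$ implies $w\in U$. This follows from
Lemma~\ref{l:metrics}(d) at a level much greater than $j$,
Lemma~\ref{l:paths}(a) and Lemma~\ref{l:metrics}(a).

\emph{Step 2. The image of the cut lies in few small sets.} Let $c_1$
and $c_2$ now bound the $\rho_j$-diameters of edges and of tiles in
$X^n$. Call a component of $X^n\setminus U$ \emph{far} if it has a
vertex with $\varphi_j>c_2+2$. Since the component is adjacent to $U$,
it then has a vertex with $c_2+2<\varphi_j\le c_1+c_2+2$. The tile of
the $j$-suffix of this vertex misses $U$, so it lies in the component.
By Lemma~\ref{l:metrics}(b), the number of far components is bounded.

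Let $U^+\supset U$ be the complement of the union of the far
components. We have $\varphi_j\le c_2+2$ on $U^+$, so
\begin{equation}\label{eq:small}
|U^+|\le C_2d^{\,n-j}.
\end{equation}

Let $W$ be a far component. Both $W$ and its complement are connected.
Hence the edges between them form a simple cycle in the dual graph.
Each of these edges has $\varphi_j\le\tau$ at one end and
$\varphi_j>\tau$ at the other. So every face on the cycle is
$j$-active, and all but at most $4C_1$ of them belong to
$\mathcal F_\tau$.

Deleting the remaining faces breaks the cycle into boundedly many
pieces. The edges of one piece are linked by distinct faces from
$\mathcal F_\tau$, so the $\theta$-images of their endpoints form a set
of $\rho'_0$-diameter at most $\varepsilon$. For a piece consisting of
one edge this holds when $n$ is large, by Lemma~\ref{l:metrics}(c).

Thus there is a constant $N\ge1$ such that the images of the endpoints
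of all edges leaving $U^+$ lie in $N$ sets $A_1,\ldots,A_N\subset Y^m$
of $\rho_0'$-diameter at most $\varepsilon$.

\emph{Step 3. Counting vertices.} Put $\eta_1=\eta/(10N)$ and choose
$L$ so that $\varepsilon\le\eta_1$. Choose $k$ so that the tiles
$\T_y\subset Y^m$, $y\in Y^k$, have $\rho'_0$-diameter at most
$\eta_1$. Choose $j_1$ so that $C_2d^{-j_1}<e^{-k}/D$.

Suppose that $w\in U$ and $\rho'_0(\theta(v),\theta(w))\ge\eta$. Along
a path in $U$ from $v$ to $w$, the distance from $\theta(v)$ to the
image of the current vertex goes from $0$ to at least $\eta$. For large
$n$ its steps are at most $\eta_1$. The points within $\eta_1$ of a
given $A_i$ account for an interval of distances of length at most
$3\eta_1$. Since $4N\eta_1<\eta$, there is $x\in U$ whose image is at
distance more than $\eta_1$ from every $A_i$.

Let $y$ be the $k$-suffix of $\theta(x)$. The tile $\T_y$ misses all
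the $A_i$. So the component of $x$ in $\theta^{-1}(\T_y)$ lies in
$U^+$. It is mapped onto $\T_y$, whence
\[
|U^+|\ge|\T_y|\ge e^{m-k}\ge d^ne^{-k}/D .
\]
This contradicts \eqref{eq:small}.
\end{proof}

Let $\theta_i\colon X^{n_i}\to Y^{m_i}$ be $D$-maps with
$n_i\to\infty$. We say that they \emph{converge} to
$p\colon J(f)\to J(g)$ if the sets
$\{(\LL(v),\LL'(\theta_i(v))):v\in X^{n_i}\}$ converge to the graph of
$p$ in the Hausdorff metric. Any Hausdorff limit of such sets is a
closed subset of $J(f)\times J(g)$ that projects onto both factors. By
Proposition~\ref{pr:equi}, it is a graph. So \emph{every such sequence
has a subsequence converging to a continuous surjection}.

\begin{proposition}\label{pr:sphere}
Suppose that $J(f)=\CS$ and that for some $D$ there are $D$-maps
$X^n\to Y^m$ with arbitrarily large $n$. Then $J(g)=\CS$.
\end{proposition}

\begin{proof}
Condition \eqref{eq:H} holds, so some sequence of $D$-maps converges to
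a continuous surjection $p\colon\CS\to J(g)$. Suppose $J(g)\neq\CS$.
Then $\sum\ell(F)^2\to0$ by Lemma~\ref{l:faces}.

The faces of the bouquet lift to compact polygons in $\HH$. Hence there
is $R$ such that every face $F$ lies in $\pi\sigma_v(B_R)$ for
$v\in\partial F$. The spherical metric is at most a constant times the
orbifold metric. By Lemma~\ref{l:area}, the spherical diameters of the
faces tend to zero and the sum of their squares is bounded.

Consider the spherical circles with a given center and with radius in a
given interval. Average over the radius as in Step~1. For each of our
$D$-maps we find one of these circles for which the sum of $\ell(F)$
over the closed faces meeting it is $o(1)$. These faces are linked by
common vertices, so the images of all their vertices form a set of
diameter $o(1)$. In the limit, $p$ is constant on a circle of the
family. The center and the interval are arbitrary, so by continuity $p$
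is constant on every circle. Then $p$ is constant, which is impossible.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{th:main}
Let $f$ and $g$ be post-critically finite rational functions of degree
at least $2$, such that $\img f$ and $\img g$ are isomorphic as
abstract groups.
\begin{enumerate}
\item If one of the functions is exceptional, then so is the other, and
$J(f)$ is homeomorphic to $J(g)$.
\item Otherwise, there are $a,b\ge1$ with $(\deg f)^a=(\deg g)^b$ and
continuous surjections $p\colon J(f)\to J(g)$ and
$q\colon J(g)\to J(f)$ such that
\[
q\circ p=f^a|_{J(f)},\qquad p\circ q=g^b|_{J(g)} .
\]
The maps $p$ and $q$ are open and finite-to-one, and they are local
homeomorphisms outside finite sets.
\item If the functions are not exceptional and one of them is a
polynomial, then $(J(f),f^a)$ and $(J(g),g^b)$ are topologically
conjugate for some $a,b\ge1$.
\end{enumerate}
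\end{theorem}

\begin{proof}
Part 1 follows from Theorem~\ref{th:wb} and the list of exceptional
groups in Subsection~\ref{ss:standard}. Suppose that $f$ and $g$ are
not exceptional, and identify both groups with $G$.

\emph{Step 1. Maps between the levels.} By Theorems~\ref{th:wb}
and~\ref{th:rubin}, there is an equivariant homeomorphism
$\Theta\colon\xo\to Y^\omega$. It preserves the uniform measures. Let
$\QQ_m$ be the pull-back under $\Theta$ of the partition of $Y^\omega$
into cylinders of level $m$. Let $m(n)$ be the largest $m$ with
$\QQ_m\preceq\PP_n$. By transitivity, it is the length of the longest
common prefix of the set $\Theta(0^n\xo)$.

Corollary~\ref{cor:blocks} for $g$ gives
$\QQ_{m(n)}\preceq\PP_n\preceq\QQ_{m(n)+c}$. So $\Theta$ induces
$e^c$-maps
\[
\theta_n\colon X^n\to Y^{m(n)} .
\]
By symmetry there are also maps of bounded degree in the opposite
direction. By Proposition~\ref{pr:sphere}, $J(f)=\CS$ if and only if
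$J(g)=\CS$. Thus \eqref{eq:H} holds in both directions.

Corollary~\ref{cor:blocks} for $f$ gives $n_1$ with
$\PP_{n_1}\preceq\QQ_{m(n)}\preceq\PP_{n_1+c'}$. Comparing the numbers
of classes, we see that $n-n_1$ is bounded. So there is $c_0$ with
\begin{equation}\label{eq:back}
\PP_{n-c_0}\preceq\QQ_{m(n)}\qquad\text{for all }n\ge c_0 .
\end{equation}

\emph{Step 2. The restrictions of $\Theta$ repeat.} Put
$u_n=\theta_n(0^n)$, and define an injective map
$\Theta_n\colon\xo\to Y^\omega$ by
\[
\Theta(0^n\xi)=u_n\,\Theta_n(\xi).
\]
Its image is a union of cylinders of level $c$, so there are finitely
many possible images.

For each element of $S$, fix an element of $\Pi'$ with the same image
in $G$. Let $s\in S$, let $s_1\cdots s_r$ be the word given by
Lemma~\ref{l:paths}(b) at the level $n$, and let $s_1'\cdots s_r'$ be
the corresponding product in $\Pi'$. It fixes $u_n$. Its restriction
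$\gamma_{n,s}\in\Pi'$ at $u_n$ satisfies
\begin{equation}\label{eq:inter}
\Theta_n(\xi^s)=\Theta_n(\xi)^{\gamma_{n,s}}\qquad(\xi\in\xo).
\end{equation}

We claim that the $\gamma_{n,s}$ lie in a finite set, if the
$\varepsilon$ of Lemma~\ref{l:paths}(b) is small enough. The points
$\sigma'_{u_n}(s_1'\cdots s_i'o')$, $0\le i\le r$, form a chain in
$\HH$ from $z'_{u_n}$ to $\gamma_{n,s}z'_{u_n}$. Its steps tend to zero
as $n\to\infty$. Its projection to $\OO'$ is the image under
$\LL'\theta_n$ of the closed path defined by the word. By
Proposition~\ref{pr:equi}, given $\eta>0$, we can choose $\varepsilon$
so that the chain splits into at most $N$ parts whose projections have
diameter at most $\eta$. Here $N$ does not depend on $n$.

Each part stays within $\eta$ of the $\Pi'$-orbit of its first point.
This point projects to the compact set $\pi'(B_{R_0'})$, so its orbit
has a uniformly bounded number of points in the ball of radius $2$
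about it. Hence, for small $\eta$ and large $n$, each part has diameter
at most $1$. Then $\gamma_{n,s}$ moves $z'_{u_n}\in B_{R_0'}$ by at
most $N$, which proves the claim.

Consequently there are $n<\bar n$ such that $\Theta_n$ and
$\Theta_{\bar n}$ have the same image and
$\gamma_{n,s}=\gamma_{\bar n,s}$ for all $s\in S$. By \eqref{eq:inter},
$\Theta_{\bar n}^{-1}\Theta_n$ commutes with $G$. By
Proposition~\ref{pr:pairs}(a), it is the identity.

\emph{Step 3. The maps $p$ and $q$.} Put $\Phi=\Theta_n=\Theta_{\bar n}$,
$a_0=\bar n-n$ and $b_0=m(\bar n)-m(n)$. Write $u_{\bar n}=u_ny$, where
$y\in Y^{b_0}$. The image of $\Phi$ has measure
$e^{m(n)}d^{-n}=e^{m(\bar n)}d^{-\bar n}$, so $d^{a_0}=e^{b_0}$. We
have $\Phi(0^{a_0}\xi)=y\,\Phi(\xi)$. Hence, for $n_i=n+ia_0$,
\[
\Theta(0^{n_i}\xi)=u_n\,y^i\,\Phi(\xi),\qquad m(n_i)=m(n)+ib_0 .
\]

It follows that for each $v\in X^{ja_0}$ there is $v^*\in Y^{jb_0}$,
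independent of $i$, with
\[
\theta_{n_{i+j}}(0^{n_i}v)=u_n\,y^i\,v^* .
\]
As $i\to\infty$, the points $\LL(0^{n_i}v)$ and $\LL'(u_ny^iv^*)$
converge, because the words have longer and longer common suffixes. The
limits of the first sequences, for all $j$ and $v$, are dense in
$J(f)$. So all limits of subsequences of $\theta_{n_i}$ coincide, and
the whole sequence converges to a continuous surjection $p$.

The maps $\theta_{n_i}$ commute with passing to prefixes, and deleting
the last letter corresponds to applying $f$ or $g$. In the limit,
\begin{equation}\label{eq:semi}
p\circ f^{a_0}=g^{b_0}\circ p .
\end{equation}

Choose $k\ge1$ with $ka_0\ge c_0$, and put $a=ka_0$ and $b=kb_0$. By
\eqref{eq:back}, for large $i$ there is a $d^a$-map
$Y^{m(n_i)}\to X^{n_i-a}$ whose composition with $\theta_{n_i}$ deletes
the last $a$ letters. A subsequence of these maps converges to a
continuous surjection $q$, and $qp=f^a$. By \eqref{eq:semi},
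$pqp=g^bp$. Since $p$ is onto, $pq=g^b$.

The map $p$ is finite-to-one, and locally injective away from the
critical points of $f^a$. It is open because $p(V)=g^b(q^{-1}(V))$ for
every $V\subset J(f)$. The same arguments apply to $q$. This proves
part 2.

\emph{Step 4. Polynomials.} If one of the functions is a polynomial,
then the loop around infinity gives an element $h\in G$ all of whose
orbits in $\xo$ are dense. A $G$-invariant clopen partition with $M$
classes is cyclically permuted by $h$, so it is the partition into
orbit closures of $h^M$. It is therefore determined by $M$. (This is
the reason for H.~Engstrom's theorem \cite{eng} that a decomposition of
a polynomial is determined by the degrees.)

Since $d^a=e^b$, we get $\PP_{ia}=\QQ_{ib}$ for all $i$. So
$\theta_{ia}$ is a bijection. Repeat Steps 2 and 3 with $n$ and
$\bar n$ chosen among the multiples of $a$. The maps $\theta_{n_i}$ are
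then bijections, and a limit of their inverses is inverse to $p$. By
\eqref{eq:semi}, $p$ is the required conjugacy.
\end{proof}

\section{Examples and applications}\label{s:examples}

We use the following standard facts about a hyperbolic post-critically
finite function \cite[\S19]{milnor}. Each Fatou component is a disc
with locally connected boundary. It has a \emph{center}, which is its
only point that is eventually mapped to a critical cycle, and
\emph{internal rays} running from the center to the boundary. The
diameters of the components tend to zero.

\subsection{Hyperbolic polynomials}

\begin{corollary}\label{cor:poly}
Let $f$ be a hyperbolic post-critically finite polynomial not conjugate
to $z^d$, and let $g$ be any hyperbolic post-critically finite rational
function. Then $\img f\cong\img g$ if and only if $(J(f),f^a)$ and
$(J(g),g^b)$ are topologically conjugate for some $a,b\ge1$.
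\end{corollary}

\begin{proof}
One direction is Theorem~\ref{th:main}. For the other, push a loop that
avoids the centers to $J(f)$ along the internal rays. This shows that
$\pi_1(J(f))$ maps onto $\pi_1(\CS\setminus P)$. So
$\img f=\img{f^a}$ is the monodromy group of the iterates of the
covering $f^a\colon J(f)\to J(f)$. The same holds for $g$.
\end{proof}

\subsection{Functions without Fatou set}

When the Julia set is the sphere, the topology says nothing, but the
group recovers the complex structure.

\begin{corollary}
Let $f$ and $g$ be post-critically finite, with $J(f)=\CS$ and $f$ not
a Latt\`es map. If $\img f\cong\img g$, then there are $a,b\ge1$ and
rational functions $U,V$ such that $U\circ V=g^b$ and $V\circ U$ is
either $f^a$ or its complex conjugate $\overline{f^a(\bar z)}$.
\end{corollary}

\begin{proof}
We saw in the proof of Theorem~\ref{th:main} that $J(g)=\CS$. The map
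$p$ is open and finite-to-one. By Sto\"ilow's theorem, $p=U\circ h$,
where $U$ is rational and $h$ is a homeomorphism. Put $V=h\circ q$.
Then $U\circ V=g^b$, so $V$ is holomorphic outside a finite set, and
hence rational. We have $V\circ U=hf^ah^{-1}$. By the uniqueness part
of Thurston's theorem \cite{dh}, $V\circ U$ is M\"obius conjugate to
$f^a$ or to its complex conjugate. The M\"obius map can be absorbed
into $U$ and $V$.
\end{proof}

\subsection{Isomorphic groups with different Julia sets}

\begin{theorem}\label{th:example}
There are two hyperbolic post-critically finite rational functions of
degree $48$ whose iterated monodromy groups are isomorphic and whose
Julia sets are not homeomorphic.
\end{theorem}

\paragraph{The functions.}
Let $P=\{1,i,\infty\}$ and
\[
Q(z)=\frac{1+i}2+\frac{1-i}4\,(z^2+z^{-2}).
\]
This is the quotient map of the Klein group $\{z\mapsto\pm z^{\pm1}\}$.
It fixes $P$ pointwise, and $P$ is its set of critical values. For
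$x\in P$, let $\iota_x$ be the involution in the Klein group that fixes
$x$. Its second fixed point $x^*$ is not in $P$, and the other two
involutions exchange $x$ and $x^*$. Write $Q=v_x\circ u_x$, where $u_x$
is the quotient map of $\iota_x$. Then $v_x$ has degree $2$, and its
critical values are the two points of $P\setminus\{x\}$.

Let $T$ be a quotient map of the rotation group of a tetrahedron
$ABCD$. It has degree $12$. Normalize it to send the vertices to $1$,
the midpoints of edges to $i$, and the centers of faces to $\infty$.
The circle through $P$ is a triangle with vertex set $P$, and its
preimage is the barycentric subdivision of the tetrahedron.

Choose the coordinate in the source so that $1$ is the vertex $A$,
$\infty$ is the center of $ABC$, and $i$ is the midpoint of $BD$. Then
$T$ fixes $P$ pointwise. The subdivision has no multiple edges, and
exactly one of its edges has both ends in $P$. This edge joins $1$ to
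$\infty$.

Put $H=Q\circ T$, $R=T\circ Q$ and $f_x=u_x\circ T\circ v_x$. Both $H$
and $R$ have post-critical set $P$, which consists of critical fixed
points. We have
\[
v_x\circ f_x=H\circ v_x,\qquad f_x\circ u_x=u_x\circ R .
\]
So $J(f_x)=v_x^{-1}(J(H))$, and the post-critical set of $f_x$ lies in
the finite subset $v_x^{-1}(P)$ of the Fatou set. Thus $f_x$ is
hyperbolic and post-critically finite, of degree $48$. We show that
$f_1$ and $f_i$ are as required.

\begin{lemma}
For every $x\in P$, $\img{f_x}\cong\img R\wr\Z/2\Z$.
\end{lemma}

\begin{proof}
We have $u_xR^n=f_x^nu_x$ and $f_x^{n+1}=u_xR^nTv_x$. So $\img{f_x}$ is
the monodromy group of the tower of coverings $u_xR^n$. The preimage
tree of this tower consists of the $R$-preimage trees of two points
exchanged by $\iota_x$. Identifying them along a path, we embed the
group into $\img R\wr\Z/2\Z$, and it maps onto $\Z/2\Z$.

The kernel of the map to $\Z/2\Z$ consists of the pairs defined by
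$(\gamma,\iota_x\gamma)$, where $\gamma$ is a loop in
$\CS\setminus Q^{-1}(P)$. It projects onto the first factor. A small
loop around $y\in P\setminus\{x\}$ gives $(s_y,1)$, because
$\iota_xy=y^*\notin P$. The two elements $s_y$ normally generate
$\img R$. So the kernel contains $\img R\times1$, and by conjugation
also $1\times\img R$.
\end{proof}

\paragraph{Contacts between Fatou components.}
A \emph{link} is the closure of the union of two distinct internal rays
with a common landing point. Its \emph{ends} are the centers of the two
rays. It is a \emph{loop} if the ends coincide. Since $H$ has no
critical points on $J(H)$, its images and lifts of links are links.
Every link is eventually mapped to one with ends in $P$.

\begin{lemma}\label{l:links}
No link of $H$ is a loop, and no two links have the same ends. Exactly
one link has both ends in $P$, and it joins $1$ to $\infty$.
\end{lemma}

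\begin{proof}
We first lift simple arcs and loops that meet $P$ only at their ends.

Let $\beta$ be an arc from $x$ to $y\ne x$. Its four $Q$-lifts are
permuted transitively by the Klein group. So they join each of $x,x^*$
to each of $y,y^*$, and exactly one of them has both ends in $P$. That
lift is isotopic relative to $P$ to a side of the triangle, so its
$T$-lifts have the same ends as the edges of the subdivision over that
side. Each of the other three has an end that is not a critical value
of $T$. Therefore:
\begin{enumerate}
\item[(A)] No two $H$-lifts of $\beta$ have the same ends. An $H$-lift
with both ends in $P$ exists if and only if $\{x,y\}=\{1,\infty\}$.
\end{enumerate}

Let $\beta$ be a loop at $x$ separating the other two points of $P$. It
bounds a disc containing exactly one point $y\in P$. The component of
the $Q$-preimage of this disc that contains $y$ is bounded by two lifts
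of $\beta$, which are exchanged by $\iota_y$. They join $x$ to $x^*$.
By symmetry, so do the other two lifts. Therefore:
\begin{enumerate}
\item[(B)] No $H$-lift of $\beta$ is a loop.
\end{enumerate}

Suppose that some link is a loop. Then there is a loop $\alpha_0$ with
its end in $P$ which is a link, and all $\alpha_n=H^n(\alpha_0)$ are
such loops. By (B), for $n\ge1$ the loop $\alpha_n$ bounds a unique
open disc $D_n$ disjoint from $P$. The disc $D_{n+1}$ has a
homeomorphic lift bounded by $\alpha_n$. This lift misses $P$, so it is
$D_n$. The angle of $D_n$ at the center is therefore at least doubled
at every step, which is impossible.

By (A), a link with both ends in $P$ joins $1$ to $\infty$. Suppose
there are two of them. They meet only at their ends, since there are no
loops. By (A), their images under $H^n$ are distinct for all $n$. They
bound a disc $D_n$ disjoint from $P$, and (A) shows that $D_{n+1}$
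lifts homeomorphically to $D_n$. The angles again give a contradiction.

For existence, take an arc from $1$ to $\infty$ and lift it repeatedly,
using (A). Its initial and final segments stay in the immediate basins
of $1$ and $\infty$, and its middle part shrinks by expansion. So the
closures of the two basins meet, and this gives a link $\alpha$.

Finally, suppose that two distinct links have the same ends. Both are
eventually mapped onto $\alpha$. At the last moment when their images
are distinct, these images are two lifts of one link $\beta$ with the
same ends. Both ends are then critical points, so the ends of $\beta$
lie in $P$. This contradicts (A).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:example}]
It remains to distinguish the Julia sets. The links of $f_x$ are the
$v_x$-lifts of the links of $H$, so none of them is a loop. Two of them
have the same ends exactly when they are the two lifts of a link
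joining the critical values of $v_x$. By Lemma~\ref{l:links}, this
happens for $x=i$ and does not happen for $x=1$.

For $x=i$, the two lifts of $\alpha$ form a Jordan curve that meets
$J(f_i)$ in two points. There are other internal rays on both sides of
the curve, and they land at other points. So these two points
disconnect $J(f_i)$.

For $x=1$, all Fatou components are Jordan domains, and the closures of
any two have at most one common point. Suppose that $Z\subset J(f_1)$
has two points and that $J(f_1)\setminus Z$ is the disjoint union of
non-empty relatively closed sets $J_1$ and $J_2$. At most one Fatou
component $U$ has $Z\subset\partial U$. Put $U=\varnothing$ if there is
none.

For every other component $V$, the set $\partial V\setminus Z$ is
connected, so it lies in $J_1$ or in $J_2$. Add $V$ to that set. Since
the diameters of the components tend to zero, we obtain a partition of
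the connected set $\CS\setminus(U\cup Z)$ into two non-empty relatively
closed sets. This is impossible. So no pair of points disconnects
$J(f_1)$.
\end{proof}

In this example the maps of Theorem~\ref{th:main} can be written down.
For $p=u_iTv_1$ and $q=u_1Tv_i$ we have $qp=f_1^2$ and $pq=f_i^2$.

\end{document}
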